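\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\cB}{\mathcal B}
\newcommand{\cW}{\mathcal W}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\par\nopagebreak}
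\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Imm}{Im}
\title{Observable sets for Schr\"odinger equations\\ on the disk with bounded potentials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
In this paper, we determine the measurable sets from which the Dirichlet
Schr\"odinger equation on the unit disk is observable. For any real potential
$V\in L^\infty$, a set is observable in some positive time if and only if it
fills at least a fixed proportion of every thin annulus along the boundary.
It is then observable in every positive time, and on every set of times of
positive measure. For time-independent potentials, this completes the interior
observability theorem of Anantharaman--L\'eautaud--Maci\`a, which concerns
smooth potentials and sets containing a neighborhood of a boundary point.
\end{abstract}

\tableofcontents

\section{Introduction}
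\subsection{Problems}
Let $\D\subset\R^2$ be the open unit disk, let $H_0=-\Delta$ be its Dirichlet
Laplacian, and let $V\in L^\infty(\D)$ be real. We consider
\begin{equation}\label{equ-sch}
\begin{cases}
i\partial_tu(t,x)=Hu(t,x),&(t,x)\in\R\times\D,\\
u(0,\cdot)=f\in L^2(\D),
\end{cases}
\qquad H=H_0+V.
\end{equation}
The operator $H$ is self-adjoint on $H^2(\D)\cap H_0^1(\D)$ and has compact
resolvent. Lebesgue measure is denoted by $|\cdot|$, and a norm without
subscript is that of $L^2(\D)$.

\begin{definition}[Observation]
Let $E\subset\D$ and $F\subset\R$ be measurable. We call $E$ observable on $F$
if there is $C<\infty$ such that
\begin{equation}\label{equ-obs}
\norm f^2\le C\int_F\norm{\ind_Ee^{-itH}f}^2\,dt\qquad(f\in L^2(\D)).
\end{equation}
When $F=(0,T)$, we say that $E$ is observable in time $T$.
\end{definition}

Whispering gallery modes concentrate on $\partial\D$, so an observable set
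must accumulate at the boundary. For smooth $V$, it suffices that the set
contain a neighborhood of one boundary point \cite{ALM}. Our problem is to find
the exact condition between these two, with no regularity assumption on $E$
or $V$.

\subsection{Main results}
\begin{definition}[Density at the boundary]
For $0<\delta\le1$ let $A_\delta=\{x:1-\delta<|x|<1\}$. For measurable
$E\subset\D$, put
\begin{equation}\label{equ-d}
d(E)=\liminf_{\delta\to0}\frac{|E\cap A_\delta|}{|A_\delta|}.
\end{equation}
\end{definition}

\begin{theorem}\label{thm-main}
Let $V\in L^\infty(\D;\R)$. For a measurable set $E\subset\D$, the four
conditions below are equivalent:
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $d(E)>0$.
\item There is $T>0$ such that $E$ is observable in time $T$.
\item For all $T>0$, $E$ is observable in time $T$.
\item $E$ is observable on every measurable $F\subset\R$ with $|F|>0$.
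\end{enumerate}
\end{theorem}

\begin{remark}
The observable sets do not depend on $V$. They include the union of the rings
$\{4^{-k}<1-|x|<2\cdot4^{-k}\}$, $k\ge1$, and the nowhere dense set
$\{re^{i\theta}:0<r<1,\ \theta\in\Gamma\}$, where $\Gamma$ is a Cantor set of
positive length. Neither contains a neighborhood of a boundary point.
The set $E$ may also be arranged in unrelated ways at different distances from
the boundary. On the other hand, an inscribed polygon and a smaller disk
tangent to $\partial\D$ are not observable in any time.
\end{remark}

\begin{remark}
By duality, (i) is necessary and sufficient for exact controllability of
\eqref{equ-sch} with controls in $L^2((0,T)\times E)$. It also gives
$\norm\varphi\le C\norm{\ind_E\varphi}$ uniformly over the eigenfunctions of
$H$. Our proof does not give an explicit constant in \eqref{equ-obs}, and we do
not treat time-dependent potentials or observation of the normal derivative.
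\end{remark}

\subsection{Earlier work and proof strategy}
Lebeau \cite{Leb} showed that the geometric control condition implies
Schr\"odinger observability. On tori the condition is not needed: every
nonempty open set is observable \cite{Jaf,AM,BBZ}. On two-dimensional tori,
Burq--Zworski \cite{BZ} allowed every set of positive measure, and
Le~Balc'h--Martin \cite{LBM} added bounded potentials. See Burq--Zhu
\cite{BZhu} for measurable space-time sets on tori, and Alphonse--Lafontaine
\cite{AlLa} for the equilateral triangle. The arguments of \cite{BZ,LBM,AlLa}
rest on versions of Zygmund's $L^4$ inequality \cite{Zyg}. On the disk that
inequality fails even for single eigenfunctions, because of caustics; see
\cite{Cha}.

The closest result is due to Anantharaman--L\'eautaud--Maci\`a
\cite[Theorem~1.2]{ALM}. For $V\in C^\infty(\overline\D)$, they prove
observability in every time from every relatively open subset of
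$\overline\D$ that meets $\partial\D$. They also treat boundary observation and,
under a unique continuation hypothesis, smooth time-dependent potentials. Their
proof uses second-microlocal measures. In \cite[Section~1.3]{ALM} they raise
the question of an approach through the Bessel eigenfunctions, which is the
route taken here. As far as we know, the characterization in
Theorem~\ref{thm-main} is new even for $V=0$ and open $E\subset\D$.

Our starting point is the work of Wang \cite{Wang} on $-\partial_x^2+|x|^{2m}$
on the line, which follows Huang--Wang--Wang \cite{HWW} and Chen--Liu--Liu
\cite{CLL}. Wang measures the density of $E$ on a length scale dictated by the
turning point. On intervals of that length, a Pr\"ufer angle converts density
into observed mass \cite[Lemma~3.4]{Wang}. The local bounds add up to a
resolvent estimate with a small residual coefficient, and a Fourier transform
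in time, as in \cite{BZ04,Miller}, gives observability.

We apply this scheme to the centrifugal potential $n^2/r^2$. An eigenfunction
of $H_0$ with angular momentum $n$ and eigenvalue $z^2$ turns at $r=|n|/z$.
The relevant scale is its \emph{depth} $1-|n|/z$, and this leads to
\eqref{equ-d}. Let $Q_\eps$ project onto the eigenfunctions of depth at most
$\eps$. If $d(E)>0$ and $\eta>0$, Proposition~\ref{prop-gl} gives
\begin{equation}\label{equ-ir}
\norm{Q_\eps u}\le N\norm{\ind_Eu}+\eta\norm u
+\frac{N+1}{w}\norm{(H_0-\lambda^2)u},\qquad \eps=\frac1{4\sqrt w},
\end{equation}
for $u\in D(H_0)$, $w\ge1$ and $\lambda\ge C_0w$. The constant $N$ does not
depend on $w$. This is what permits short times and bounded potentials.

The new difficulty is that many angular momenta share one spectral window and
can cancel on $E$. Moreover, the rescaled sets $E\cap A_\delta$ have no
compactness as $\delta\to0$. We first prove a Hilbert--Schmidt bound for modes
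of comparable depth, which replaces Zygmund's inequality. A rotation argument
then excludes cancellation among these modes. The idea of combining a dimension
bound with small translations of the set comes from Amrein--Berthier \cite{AB}
and from Nazarov's work on lacunary series \cite{Naz}. Next, we separate
different depths by subharmonicity, using the fact that the angular spectrum of
a window is bounded above.

The modes whose depth stays away from zero are treated by a weak limit.
The limit is a Schr\"odinger equation on a circle, with $V$ averaged along
chords. It is the counterpart of the equations found in \cite{AM,ALM}, and we
derive it directly from the Pr\"ufer angle.

\subsection{Declaration of AI Use}
This manuscript, including its proofs, was produced by an AI system. It has not
been refereed.

\section{Bessel modes and a local oscillatory estimate}
\subsection{Preliminaries}
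We use polar coordinates, with $\theta\in\T=\R/2\pi\Z$, and the measure
$d\mu=dr\,d\theta/(2\pi)$. Multiplication by $\sqrt{2\pi r}$ is unitary from
$L^2(\D)$ onto $L^2(\mu)$ and commutes with rotations and multiplication
operators. We identify the two spaces in this way. Note that
$\mu(A_\delta)=\delta$, and that $d(E)>0$ if and only if there is
$0<\gamma\le1$ with
\begin{equation}\label{equ-thick}
\mu(E\cap A_\delta)\ge\gamma\delta\qquad(0<\delta\le1).
\end{equation}
The notation $X\asymp Y$ stands for $cY\le X\le CY$. In this section constants
are absolute unless they carry a subscript showing their dependence.
We need two classical facts.

\medskip\noindent\textbf{Fact 1. Bessel functions}
\cite[Chapters V, VII, XV]{Watson}.
Let $n\ge0$ be an integer. The positive zeros $j_{n,1}<j_{n,2}<\cdots$ of $J_n$
exceed $n$, consecutive zeros differ by more than $2$, and
$\int_0^1J_n(j_{n,k}r)^2r\,dr=J_n'(j_{n,k})^2/2$. For fixed $n$, as
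$z,k\to\infty$,
\[
J_n(z)=\sqrt{\frac2{\pi z}}\Bigl(\sin\bigl(z-\tfrac{n\pi}2+\tfrac\pi4\bigr)+o(1)\Bigr),
\qquad j_{n,k}=\bigl(k+\tfrac n2-\tfrac14\bigr)\pi+o(1).
\]

\noindent\textbf{Fact 2. Unique continuation.}
An eigenfunction of $H$ cannot vanish on a set of positive measure. Indeed, it
would have a zero of infinite order \cite{dFG}, contrary to strong unique
continuation for bounded potentials \cite{Car}.

\begin{lemma}\label{lem-u}
Let $\mathcal A$ be a semibounded self-adjoint operator with compact resolvent
on an $L^2$ space. Suppose that no eigenfunction vanishes almost everywhere on
the set $S$. If $|F|>0$ and $\ind_Se^{-it\mathcal A}f=0$ for almost every
$t\in F$, then $f=0$.
\end{lemma}
\begin{proof}
We may assume $\mathcal A\ge0$. For $g\in L^2(S)$, the function
$t\mapsto\ip{e^{-it\mathcal A}f}{g}$ is bounded and continuous on
$\{\Imm t\le0\}$ and holomorphic in the interior. It vanishes on a real set of
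positive measure, so it is zero by the theorem of F. and M. Riesz. Multiplying
by $e^{it\omega}$ and averaging over long time intervals, we see that the
component of $f$ in $\ker(\mathcal A-\omega)$ vanishes on $S$. Every such
component is therefore zero.
\end{proof}

A \emph{mode} is a pair $a=(n_a,k_a)$ with $n_a\in\Z$ and $k_a\in\{1,2,\dots\}$.
Put $z_a=j_{|n_a|,k_a}$ and
\[
e_a=f_a(r)e^{in_a\theta},\qquad
f_a(r)=-\sqrt{2r}\,\frac{J_{|n_a|}(z_ar)}{J_{|n_a|}'(z_a)}.
\]
The $e_a$ form an orthonormal basis of $L^2(\mu)$, and $H_0e_a=z_a^2e_a$. Set
\[
\rho_a=|n_a|/z_a,\qquad\delta_a=1-\rho_a,\qquad\kappa_a=z_a\delta_a^{3/2}.
\]
Thus $\rho_a$ is the turning point and $\delta_a$ is the depth. For a set $\cB$
of modes, $X_\cB$ denotes the closed span of $\{e_a:a\in\cB\}$. The operator
$Q_\eps$ is the orthogonal projection onto $X_{\{a:\,\delta_a\le\eps\}}$.

\subsection{The Pr\"ufer angle}
For real $n$ and $z>|n|$, let $\Phi(z,n)=\sqrt{z^2-n^2}-n\arccos(n/z)$. Then
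\begin{equation}\label{equ-Phi}
\partial_z\Phi=\sqrt{1-n^2/z^2},\qquad\partial_n\Phi=-\arccos(n/z),\qquad
\partial_n^2\Phi=(z^2-n^2)^{-1/2}.
\end{equation}
Also $\Phi(z,-n)=\Phi(z,n)+\pi n$ and $\Phi(z,|n|)\asymp z(1-|n|/z)^{3/2}$.
The next lemma is a form of Debye's expansion; sharper bounds are in
\cite{FLPS}. We include the proof because its formulas are used afterwards.

\begin{lemma}\label{lem-pr}
For each $n\in\Z$ there is a continuous increasing function $\Theta(\cdot,n)$
on $(|n|,\infty)$ such that $J_{|n|}(z)=0$ exactly when $\Theta(z,n)\in\pi\Z$.
For $n\ge0$ we have $\Theta(j_{n,k},n)=k\pi$. If $\xi=\Phi(z,|n|)\ge1$, then
\begin{equation}\label{equ-Th}
\Theta(z,n)=\Phi(z,n)+\frac\pi4-\frac{h(n/z)}z+O(\xi^{-2}),\qquad
h(\rho)=\frac{3+2\rho^2}{24(1-\rho^2)^{3/2}},
\end{equation}
and $h(n/z)/z=O(\xi^{-1})$. Moreover, $\kappa_a\asymp k_a$ for all modes.
\end{lemma}
\begin{proof}
Let $n\ge0$. As a function of $\xi$, $Y=(z^2-n^2)^{1/4}J_n(z)$ satisfies
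\[
Y''+(1+\psi)Y=0,\qquad\psi=\frac{z^2(z^2+4n^2)}{4(z^2-n^2)^3}.
\]
The function $\psi$ is positive and decreasing, and $\psi\le C\xi^{-2}$.
Write $Y=R\sin\Theta$ and $Y'=R\cos\Theta$ with $R>0$. Then
\begin{equation}\label{equ-pr}
\Theta'=1+\psi\sin^2\Theta,\qquad(\log R)'=-\psi\sin\Theta\cos\Theta.
\end{equation}
Hence $\log R$ and $\Theta-\xi$ converge as $\xi\to\infty$. Since
$\xi=z-n\pi/2+o(1)$, Fact~1 allows us to choose the branch with
\[
\Theta=\xi+\frac\pi4-\int_\xi^\infty\psi\sin^2\Theta .
\]
Direct integration gives $\frac12\int_\xi^\infty\psi=h(n/z)/z$. Since
$\cos2\Theta=\frac12(\sin2\Theta)'+O(\psi)$ and $\psi$ is monotone, an
integration by parts gives $\int_\xi^\infty\psi\cos2\Theta=O(\xi^{-2})$ for
$\xi\ge1$. This proves \eqref{equ-Th}.

The angle increases by $\pi$ between consecutive zeros, and
$\Theta(j_{n,k},n)-k\pi\to0$ as $k\to\infty$ by Fact~1. So
$\Theta(j_{n,k},n)=k\pi$ for all $k$. At this zero,
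$(k-\frac14)\pi\le\xi\le Ck$, which gives $\kappa_a\asymp k_a$. For $n<0$, set
$\Theta(z,n)=\Theta(z,|n|)+\pi|n|$.
\end{proof}

For $0\le\rho<1$ and for a mode $a$, define
\[
m_\rho(r)=\frac{r\,\ind_{(\rho,1)}(r)}{\sqrt{1-\rho^2}\sqrt{r^2-\rho^2}},
\qquad
\varphi_a(r)=\Phi(z_a,n_a)-\Phi(z_ar,n_a)\quad(r>\rho_a).
\]
The function $m_\rho$ is a probability density on $(0,1)$. Part (ii) below is
the analogue of \cite[Lemma~3.4]{Wang} for a Bessel mode.

\begin{lemma}\label{lem-lo}
There are $c_*,C>0$ such that the following hold.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item $\norm{f_a}_\infty^2\le3\kappa_a/\delta_a$, and
$\norm{\ind_{\D\setminus A_s}e_a}^2\le4\delta_a/s$ for $0<s\le1$.
\item $|e_a|^2\le C/\delta_a$ on $A_{\delta_a/2}$, and every measurable
$S\subset A_{\delta_a/2}$ satisfies
\begin{equation}\label{equ-lo}
\norm{\ind_Se_a}^2\ge c_*\bigl(\mu(S)/\delta_a\bigr)^3.
\end{equation}
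\item $\norm{f_a-\sqrt{2m_{\rho_a}}\sin\varphi_a}_{L^2(0,1)}\to0$ as
$\kappa_a\to\infty$, uniformly in $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
We drop the index $a$ on $f,n,z,\rho,\delta,\kappa$. For $g=f/\sqrt r$, the
radial equation gives
\[
\int_0^1g'^2r\,dr+n^2\int_0^1(r^{-2}-1)f^2\,dr=z^2-n^2\le2z^2\delta.
\]
Therefore $f(r)^2\le2\int_r^1|gg'|s\,ds\le3z\delta^{1/2}$. Since
$r^{-2}-1\ge2(1-r)$, we also get $\int(1-r)f^2\,dr\le4\delta$ when
$\delta\le1/2$. For $\delta>1/2$ this bound is trivial. This proves (i).

Fix $0<\sigma\le1/2$ and let $r=1-\delta y$ with $0\le y\le1-\sigma$. Then
$r\ge\sigma$, and
\begin{equation}\label{equ-y}
\delta m_\rho=\frac r{\sqrt{(1+\rho)(r+\rho)(1-y)}},\qquad
\frac1\kappa\frac{d\varphi_a}{dy}=\frac{\sqrt{(1-y)(r+\rho)}}r.
\end{equation}
Both functions are at least $c_\sigma$ and have $C^2$ norm in $y$ at most
$C_\sigma$. With $R$ and $\Theta$ regarded as functions of $z$, the definition
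of $f$ becomes
\[
f=\sqrt{2m_\rho}\,R_a\sin\Theta_a,\qquad
R_a(r)=\frac{R(zr)}{R(z)},\quad\Theta_a(r)=\Theta(z,n)-\Theta(zr,n).
\]
Since $\Phi(zr,|n|)\ge c\sigma^{3/2}\kappa$ and $\kappa\ge c$, \eqref{equ-pr}
gives
\begin{equation}\label{equ-wkb}
|\log R_a|+|\Theta_a-\varphi_a|\le C_\sigma/\kappa,\qquad
c_\sigma\kappa\le d\Theta_a/dy\le C_\sigma\kappa.
\end{equation}

Take $\sigma=1/2$. Then $f^2\asymp\delta^{-1}\sin^2\Theta_a$, and the set of
$y\in[0,1/2]$ with $|\sin\Theta_a|<\eps$ has length at most $C\eps$. Thus
$\norm{\ind_Se_a}^2\ge c\eps^2(\mu(S)/\delta-C\eps)$. The choice
$\eps=\mu(S)/(2C\delta)$ proves (ii).

For (iii), let $I=[\rho+\sigma\delta,1]$. By \eqref{equ-wkb}, the two functions
differ by $O_\sigma(1/\kappa)$ in $L^2(I)$. Direct integration gives
\begin{equation}\label{equ-turn}
\int_{(0,1)\setminus I}m_\rho\,dr\le\sqrt\sigma.
\end{equation}
By \eqref{equ-y} and an integration by parts,
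$\int_Im_\rho\cos2\varphi_a\,dr=O_\sigma(1/\kappa)$. Hence
$\int_If^2\ge1-\sqrt\sigma-O_\sigma(1/\kappa)$. As $f$ is normalized, its mass
outside $I$ is at most $\sqrt\sigma+O_\sigma(1/\kappa)$. Let $\kappa\to\infty$
and then $\sigma\to0$.
\end{proof}

\subsection{Spectral windows}
Fix a large absolute constant $C_0\ge10$. A pair $(\lambda,w)$ is
\emph{admissible} if $w\ge1$ and $\lambda\ge C_0w$. Its window is
\[
\cW(\lambda,w)=\{a:|z_a^2-\lambda^2|\le w\}.
\]
Every mode in the window satisfies $|z_a-\lambda|\le w/\lambda\le1/10$.

\begin{lemma}\label{lem-w}
The modes of an admissible window have the following properties.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item Their angular momenta $n_a$ are distinct.
\item Those with $n_a\ge0$ and $\delta_a\le1/2$ have distinct indices $k_a$.
At most $C_K$ modes of the window satisfy $\kappa_a\le K$.
\item $2w/\lambda^2\le\delta_a/8$.
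\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from the spacing of the zeros. If $0\le n<n'$, the min--max
principle gives $j_{n',k}^2-j_{n,k}^2\ge n'^2-n^2\ge n'$. For the modes in the
first assertion of (ii) we have $n_a\ge z_a/2>2w$, so two of them cannot share
an index $k$. The second assertion follows from $\kappa_a\asymp k_a$, since a
mode with $\delta_a>1/2$ and $\kappa_a\le K$ has $z_a\le3K$. Finally,
$\kappa_a\ge c$ gives $\delta_a\ge c\lambda^{-2/3}$, while
$w/\lambda^2\le1/(C_0\lambda)$. This proves (iii) for large $C_0$.
\end{proof}

\section{Sufficient conditions}
\subsection{Observation of modes of comparable depth}
Let $M\ge1$ and $0<\delta\le1$. An \emph{$(M,\delta)$-block} is a set
\[
\cB=\{a\in\cW(\lambda,w):n_a\ge0,\ \delta\le\delta_a\le8\delta\},
\]
where $(\lambda,w)$ is admissible and $w\delta^2\le M$. Negative angular momenta
will be handled by the reflection $\theta\mapsto-\theta$.

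\begin{lemma}\label{lem-hs}
Let $M\ge1$ and $\eta>0$. There is $C=C(M,\eta)$ such that every
$(M,\delta)$-block $\cB$ admits functions
$\tilde e_a=\tilde f_a(r)e^{in_a\theta}$, $a\in\cB$, with
$\norm{e_a-\tilde e_a}\le\eta$, $|\tilde e_a|^2\le C/\delta$ and
\begin{equation}\label{equ-hs}
\sum_{a\ne b}|\ip{\ind_S\tilde e_a}{\tilde e_b}|^2\le C\mu(S)/\delta
\qquad\text{for all measurable }S\subset\D.
\end{equation}
\end{lemma}
\begin{proof}
The functions $\tilde f_a$ will be real. By Parseval's identity in $\theta$ and
Lemma~\ref{lem-w}(i), it suffices for \eqref{equ-hs} to show that for every
integer $\ell\ge1$,
\begin{equation}\label{equ-bes}
\sum_{n_b-n_a=\ell}\Bigl|\int_0^1g\tilde f_a\tilde f_b\,dr\Bigr|^2
\le\frac C\delta\int_0^1|g|^2\,dr\qquad(g\in L^2(0,1)).
\end{equation}
Put $\kappa=\lambda\delta^{3/2}$, so that $\kappa_a\asymp\kappa$ on $\cB$. Let
$K=K(M,\eta)$ be large. If $\kappa\le K$, the block has a bounded number of
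elements by Lemma~\ref{lem-w}(ii). We can then take $\tilde f_a=f_a$, by
Lemma~\ref{lem-lo}(i).

From now on $\kappa>K$, and constants may depend on $M,\eta$ but not on $K$.
Let $I$ be the smallest real interval containing the $n_a$, $a\in\cB$. We have
\begin{equation}\label{equ-close}
|n_a/\lambda-\rho_a|\le w/\lambda^2\le M\delta/\kappa^2,\qquad
\delta^{1/2}|z_a-\lambda|\le M/\kappa.
\end{equation}
In particular, $1-n/\lambda\asymp\delta$ on $I$. Fix $\ell$, let $\cN$ be the
set of $n$ such that both $n$ and $n+\ell$ are angular momenta of $\cB$, and
put $L=\lambda\delta^{1/2}/\ell$. We may assume $\cN\ne\varnothing$.

\step{Step 1. Counting pairs with a given difference.}
We claim that an interval of length $L$ contains at most $C$ points of $\cN$.
By Lemma~\ref{lem-pr}, \eqref{equ-Phi} and \eqref{equ-close},
\begin{equation}\label{equ-q}
\Phi(\lambda,n_a)=\pi(k_a-\tfrac14)+O(1/\kappa)\qquad(a\in\cB).
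\end{equation}
If $\delta\le1/16$, the $k_a$ are distinct. Since
$|\partial_n\Phi(\lambda,\cdot)|\le C\delta^{1/2}$ on $I$, it follows that
\begin{equation}\label{equ-sep}
|n_a-n_b|\ge c\delta^{-1/2}\qquad(a\ne b).
\end{equation}
For $\delta>1/16$, this holds because the $n_a$ are distinct integers.
In particular, $\ell\ge c\delta^{-1/2}$.

The function $n\mapsto\Phi(\lambda,n+\ell)-\Phi(\lambda,n)$ has derivative
comparable to $1/L$ on $I\cap(I-\ell)$, by \eqref{equ-Phi}. By \eqref{equ-q},
its values on $\cN$ lie within $C/\kappa$ of $\pi\Z$. The points of $\cN$ in an
interval of length $L$ are therefore covered by at most $C$ intervals of length
\[
CL/\kappa=C/(\ell\delta)\le C\delta^{-1/2}.
\]
Now \eqref{equ-sep} proves the claim.

\step{Step 2. Cutting off the turning point.}
Choose a small $\sigma=\sigma(\eta)$ and $\chi\in C_c^\infty(0,1-\sigma)$ with
$0\le\chi\le1$ and $\chi=1$ on $[\sigma,1-2\sigma]$. Set
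\[
\varphi(r,n)=\Phi(\lambda,n)-\Phi(\lambda r,n),\qquad
\tilde f_a(r)=\chi\Bigl(\frac{1-r}{\delta_a}\Bigr)\sqrt{2m_{\rho_a}(r)}\,\sin\varphi(r,n_a).
\]
On the support of this cutoff, \eqref{equ-close} gives
$|\varphi(r,n_a)-\varphi_a(r)|\le C/\kappa$ and
\begin{equation}\label{equ-supp}
r\ge\sigma,\qquad\sigma\delta/2\le r-n/\lambda\le9\delta
\qquad(n\in I,\ n\le n_a).
\end{equation}
By \eqref{equ-y} and \eqref{equ-turn}, the integral of $m_{\rho_a}$ over the
set where the cutoff differs from $1$ is at most an absolute constant times
$\sqrt\sigma$. Lemma~\ref{lem-lo}(iii) thus gives
$\norm{e_a-\tilde e_a}\le\eta$, if $\sigma$ is small and then $K$ is large.
In the variable $y=(1-r)/\delta$, \eqref{equ-y} shows that
\[
\tilde f_a=\delta^{-1/2}\Gamma_{n_a}(y)\sin\varphi(r,n_a),\qquad
\Gamma_{n_a}\in C_c^\infty(0,8),\quad\norm{\Gamma_{n_a}}_{C^2}\le C.
\]

\step{Step 3. Almost orthogonality.}
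For $n\in\cN$, put $\phi_n^\pm=\varphi(\cdot,n+\ell)\pm\varphi(\cdot,n)$.
Expanding the product of sines, we see that \eqref{equ-bes} follows if, for each
sign, the functions $\Gamma_n\Gamma_{n+\ell}e^{i\phi_n^\pm}$, $n\in\cN$, have a
Gram matrix of norm at most $C$ in $L^2(dy)$.

Let $p=\partial_y\varphi=\delta\sqrt{\lambda^2-n^2/r^2}$ and
$Z=\delta^{-1}(1-n^2/(\lambda r)^2)$. Then
\[
-\partial_np=\frac{n\delta^{1/2}}{\lambda}\,r^{-2}Z^{-1/2},\qquad
-\partial_n^2p=\frac1{\lambda\delta^{1/2}}\,r^{-2}Z^{-3/2}.
\]
In the range \eqref{equ-supp}, both $r$ and $Z$ are comparable to $1$ and have
bounded $y$-derivatives of orders one and two. Let $n<n'$ belong to $\cN$, and
set $\Psi_\pm=\phi_n^\pm-\phi_{n'}^\pm$. On the support of $\Gamma_{n'+\ell}$,
\begin{align*}
\Psi_-'(y)&=-\int_n^{n'}\!\!\int_0^\ell\partial_n^2p(y,s+s')\,ds'\,ds\ge c\,\frac{n'-n}L,\\
\Psi_+'(y)&=-\int_n^{n'}\bigl(\partial_np(y,s)+\partial_np(y,s+\ell)\bigr)\,ds
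\ge c\,\frac{n'-n}L\cdot\frac{\delta(n+\ell)}\ell.
\end{align*}
The last factor is bounded below. This is clear for $\delta>1/16$, and
otherwise $n\ge c\lambda$ and $\ell\le9\lambda\delta$. The integrands have one
sign, so the same formulas give $|\Psi_\pm''|+|\Psi_\pm'''|\le C\Psi_\pm'$.
Two integrations by parts bound the $(n,n')$ entry of the Gram matrix by
$C(1+|n-n'|/L)^{-2}$. By Step~1 the row sums are bounded, and Schur's test
finishes the proof.
\end{proof}

\begin{lemma}\label{lem-ui}
Fix $M\ge1$. The following statements hold uniformly in $\delta$ and in the
$(M,\delta)$-block $\cB$.
\begin{enumerate}[label=\textup{(\roman*)},nosep]
\item For each $\eta>0$ there is $\beta>0$ such that
$\norm{\ind_Su}\le\eta\norm u$ whenever $u\in X_\cB$ and $\mu(S)\le\beta\delta$.
\item For each $\beta>0$ there are $c>0$ and $D_0<\infty$ with this property.
If $S\subset A_{\delta/2}$ and $\mu(S)\ge\beta\delta$, then any subspace of
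$X_\cB$ on which $\norm{\ind_Su}\le c\norm u$ has dimension at most $D_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $u=\sum c_ae_a$, let $\tilde u=\sum c_a\tilde e_a$. The $n_a$ are distinct,
so $\norm{u-\tilde u}\le\max_a\norm{e_a-\tilde e_a}\,\norm u$. The quadratic
form $\norm{\ind_S\tilde u}^2$ is the sum of its diagonal part and a form
$\ip{\mathcal Ku}{u}$, where $\norm{\mathcal K}_{\rm HS}^2\le C\mu(S)/\delta$
by \eqref{equ-hs}.

For (i), apply Lemma~\ref{lem-hs} with $\eta/2$. Then
$\norm{\ind_S\tilde u}^2\le(C\beta+\sqrt{C\beta})\norm u^2$, and it remains to
take $\beta$ small.

For (ii), define $c$ by $16c^2=c_*(\beta/8)^3$, so that
$\norm{\ind_Se_a}\ge4c$ by \eqref{equ-lo}. Apply Lemma~\ref{lem-hs} with
$\eta=c$. The diagonal entries are at least $9c^2$. A unit vector $u$ of the
subspace has $\norm{\ind_S\tilde u}^2\le4c^2$, and hence
$\ip{\mathcal Ku}{u}\le-5c^2$. Summing squares over an orthonormal basis bounds
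the dimension by $\norm{\mathcal K}_{\rm HS}^2/(25c^4)$.
\end{proof}

\begin{proposition}\label{prop-bl}
Given $M\ge1$ and $\beta>0$, there is $c>0$ such that
$\norm{\ind_Su}\ge c\norm u$ for every $(M,\delta)$-block $\cB$, every
$u\in X_\cB$, and every $S\subset A_{\delta/2}$ with $\mu(S)\ge\beta\delta$.
\end{proposition}
\begin{proof}
A \emph{null sequence} of size $\beta$ and dimension $D\ge1$ consists of
$(M,\delta_j)$-blocks $\cB_j$, sets $S_j\subset A_{\delta_j/2}$ with
$\mu(S_j)\ge\beta\delta_j$, and $D$-dimensional subspaces
$X_j\subset X_{\cB_j}$ such that
\[
\sup\{\norm{\ind_{S_j}u}:u\in X_j,\ \norm u=1\}\longrightarrow0.
\]
Let $D(\beta)$ be the largest dimension of a null sequence of size $\beta$,
with $D(\beta)=0$ if there is none. This function is nonincreasing, is finite
by Lemma~\ref{lem-ui}(ii), and vanishes for $\beta>1/2$. We must show that it
vanishes for all $\beta>0$.

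Otherwise it equals a positive integer $D$ on some interval of positive length.
Choose $\beta_1$ with $D(\beta_1)=D$ and
$\beta_1<\beta_*:=\sup\{\beta:D(\beta)=D\}$. Put $c_1=c_*(\beta_1/8)^3$. By
Lemma~\ref{lem-ui}(i), there is $0<\eps<(\beta_*-\beta_1)/2$ such that
$\mu(S)\le\eps\delta$ implies $\norm{\ind_Su}^2\le c_1\norm u^2/2$ on the span
of any $(M,\delta)$-block. Take a null sequence of size $\beta_*-\eps/2$ and
dimension $D$.

Let $S_j^\tau$ be the rotation of $S_j$ by the angle $\tau$. For a unit vector
$u=\sum c_ae_a\in X_j$, orthogonality in $\theta$ and \eqref{equ-lo} give
\[
\frac1{2\pi}\int_0^{2\pi}\norm{\ind_{S_j^\tau}u}^2\,d\tau
=\sum_a|c_a|^2\norm{\ind_{S_j}e_a}^2\ge c_1.
\]
If $\mu(S_j^\tau\setminus S_j)<\eps\delta_j$ for all $\tau$, the left side would
be at most $c_1/2+o(1)$. This is impossible for large $j$. The function
$\tau\mapsto\mu(S_j^\tau\setminus S_j)$ is continuous and vanishes at $0$, so
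some rotation $S_j'$ of $S_j$ satisfies
\[
\mu(S_j'\setminus S_j)=\eps\delta_j.
\]
Let $X_j'\subset X_{\cB_j}$ be the image of $X_j$ under the same rotation. Then
$(\cB_j,S_j',X_j')$ is also a null sequence.

Suppose that, along a subsequence, some unit vectors $u_j'\in X_j'$ stay at
distance at least $c>0$ from $X_j$. Every unit vector of $X_j+\mathbb Cu_j'$
then has bounded components in $X_j$ and $\mathbb Cu_j'$. These spaces and the
sets $S_j\cap S_j'$ form a null sequence of dimension $D+1$ and size
$\beta_*-3\eps/2\ge\beta_1$. This contradicts $D(\beta_1)=D$.

Hence the distance from unit vectors of $X_j'$ to $X_j$ tends to zero
uniformly. It follows that $(\cB_j,S_j\cup S_j',X_j')$ is a null sequence of
dimension $D$ and size $\beta_*+\eps/2$. This contradicts the definition of
$\beta_*$.
\end{proof}

\subsection{Separation of depths and a resolvent estimate}
The next lemma shows that smallness on a measurable set survives an angular
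frequency cutoff, provided that the cutoff is measured from the end of the
spectrum.

\begin{lemma}\label{lem-os}
Let $\phi\in C_c([0,\infty))$. For each $j$, let $L_j\subset\D$ be an annulus
centered at $0$, with probability measure $\nu_j=\mu/\mu(L_j)$. Let
$S_j\subset L_j$ be measurable, $h_j>0$, $\Lambda_j\in\R$, and consider finite
sums
\[
u_j=\sum_{n\le\Lambda_j}u_{j,n}(r)e^{in\theta},\qquad
v_j=\sum_{n\le\Lambda_j}\phi\bigl(h_j(\Lambda_j-n)\bigr)u_{j,n}(r)e^{in\theta}.
\]
If $\norm{u_j}_{L^2(\nu_j)}$ is bounded and
$\norm{\ind_{S_j}u_j}_{L^2(\nu_j)}\to0$, then
$\nu_j(S_j\cap\{|v_j|>\eps\})\to0$ for every $\eps>0$.
\end{lemma}
\begin{proof}
By the Stone--Weierstrass theorem, $\phi$ is a uniform limit on $[0,\infty)$ of
linear combinations of the functions $e^{-sx}$, $s>0$. Since
$\norm{v_j}_{L^2(\nu_j)}\le\norm\phi_\infty\norm{u_j}_{L^2(\nu_j)}$,
Chebyshev's inequality reduces the proof to $\phi(x)=e^{-sx}$.

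Let $\varrho=e^{-sh_j}$ and $N=\lfloor\Lambda_j\rfloor$. For fixed $r$, the
polynomial $G(\zeta)=\sum_nu_{j,n}(r)\zeta^{N-n}$ satisfies
$|G(e^{-i\theta})|=|u_j|$ and $|G(\varrho e^{-i\theta})|\ge|v_j|$. Let
$\mathcal P$ be convolution in $\theta$ with the Poisson kernel of radius
$\varrho$, and put $p_j=\mathcal P\ind_{S_j}$. For $K\ge1$, subharmonicity of
$\log|G|$ and Jensen's inequality give
\[
K^{p_j}|v_j|^2\le\exp\mathcal P\log\bigl(K^{\ind_{S_j}}|u_j|^2\bigr)
\le\mathcal P\bigl(K^{\ind_{S_j}}|u_j|^2\bigr).
\]
Choose $K=K_j\to\infty$ with $K_j\norm{\ind_{S_j}u_j}_{L^2(\nu_j)}^2$ bounded.
Then, for each fixed $t>0$,
\[
\int_{\{p_j\ge t\}}|v_j|^2\,d\nu_j\le CK_j^{-t}\longrightarrow0.
\]
It remains to show that $\nu_j(S_j\cap\{p_j<t\})\le Ct$. Divide $\T$ into equal
arcs of length between $(1-\varrho)/2$ and $1-\varrho$. The Poisson kernel is at
least $c/(1-\varrho)$ for $|\theta|\le1-\varrho$. So, for fixed $r$, if an arc
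contains a point with $p_j<t$, then $S_j$ occupies a proportion at most $Ct$ of
that arc. Summing over the arcs and integrating in $r$ gives the bound.
\end{proof}

\begin{proposition}\label{prop-gl}
For $0<\gamma\le1$ and $\eta>0$ there is $N=N(\gamma,\eta)$ with the following
property. If $E$ satisfies \eqref{equ-thick}, $(\lambda,w)$ is admissible and
$\eps=1/(4\sqrt w)$, then
\begin{equation}\label{equ-gl}
\norm{Q_\eps u}\le N\norm{\ind_Eu}+\eta\norm u\qquad(u\in X_{\cW(\lambda,w)}).
\end{equation}
\end{proposition}
\begin{proof}
Let $L_\delta=A_{\delta/2}\setminus A_{\gamma\delta/4}$. Then
$\delta/4\le\mu(L_\delta)\le\delta/2$ and $\mu(E\cap L_\delta)\ge\gamma\delta/4$.

\step{Step 1. An estimate on one layer.}
We claim that for each $\eta'>0$ there is $N'=N'(\gamma,\eta')$ such that, for
$0<\delta\le\eps/4$ and $u=\sum c_ae_a\in X_{\cW(\lambda,w)}$,
\begin{equation}\label{equ-layer}
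\sum_{2\delta\le\delta_a\le4\delta}|c_a|^2
\le N'\norm{\ind_{E\cap L_\delta}u}^2+\eta'\norm{\ind_{L_\delta}u}^2.
\end{equation}
By reflection, it suffices to bound the part of the sum with $n_a\ge0$. If this
fails, there are $E_j,\lambda_j,w_j,\delta_j,u_j$ for which that part equals
$1$, while $\norm{\ind_{L_{\delta_j}}u_j}$ is bounded and
$\norm{\ind_{E_j\cap L_{\delta_j}}u_j}\to0$.

Take $\phi\in C_c(3/2,8)$ equal to $1$ on $[2,5]$. Put
$\Lambda_j=\lambda_j+w_j/\lambda_j$ and $h_j=1/(\Lambda_j\delta_j)$. All modes
of the window satisfy $n_a\le z_a\le\Lambda_j$. If $n_a<0$, then
$h_j(\Lambda_j-n_a)>1/\delta_j>8$. If $n_a\ge0$, then
\[
0\le h_j(\Lambda_j-n_a)-\frac{\delta_a}{\delta_j}
\le\frac{2w_j}{\lambda_j^2\delta_j}\le\frac12.
\]
The last inequality is Lemma~\ref{lem-w}(iii), applied to a mode of depth at
most $4\delta_j$. Consequently the function $v_j$ of Lemma~\ref{lem-os} lies in
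the span of a $(1,\delta_j)$-block, and $\norm{v_j}\ge1$.

Apply Lemma~\ref{lem-os} to $\delta_j^{1/2}u_j$ on $L_{\delta_j}$. For large
$j$, it gives sets $S_j\subset E_j\cap L_{\delta_j}$ with
$\mu(S_j)\ge\gamma\delta_j/8$ and $\sup_{S_j}\delta_j^{1/2}|v_j|\to0$. Hence
$\norm{\ind_{S_j}v_j}\to0$, contrary to Proposition~\ref{prop-bl}.

\step{Step 2. Summation over the layers.}
Add \eqref{equ-layer} over $\delta=2^{-i}\eps/4$, $i\ge0$. The intervals
$[2\delta,4\delta]$ cover $(0,\eps]$, and each point of $\D$ belongs to at most
$C_\gamma$ of the layers. Taking $\eta'=\eta^2/C_\gamma$ proves \eqref{equ-gl}.
\end{proof}

For $u\in D(H_0)$, the component orthogonal to the window has norm at most
$w^{-1}\norm{(H_0-\lambda^2)u}$. Thus \eqref{equ-gl} implies \eqref{equ-ir}.

\subsection{From high energy to observation in time}
We use the Fourier transform
$\widehat v(\tau)=(2\pi)^{-1/2}\int e^{it\tau}v(t)\,dt$, and we write
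$\norm\cdot_*$ for the norm of $L^2(\R;L^2(\D))$. For $B\in L^\infty(\D)$, let
$B_N$ be its $N$th Fej\'er mean in $\theta$. Then
$\norm{B_N}_\infty\le\norm B_\infty$, and $B_N\to B$ in measure.

For a mode $a$, define $\alpha_a\in(0,\pi)$ by $n_a=z_a\cos\alpha_a$. Let
$z_a\to\infty$ with $\delta_a$ bounded below, and let $\ell\in\Z$ and
$\omega\in\R$ stay bounded. By \eqref{equ-Phi}, \eqref{equ-Th} and Taylor's
formula,
\begin{equation}\label{equ-tay}
\Theta\bigl(\sqrt{z_a^2+\omega},n_a+\ell\bigr)-\Theta(z_a,n_a)
=-\ell\alpha_a+\frac1{2z_a}\Bigl(\frac{\ell^2}{\sin\alpha_a}+\omega\sin\alpha_a\Bigr)
+O(z_a^{-2}).
\end{equation}

\begin{proposition}\label{prop-suf}
If $d(E)>0$ and $|F|>0$, then $E$ is observable on $F$.
\end{proposition}
\begin{proof}
We may assume that $F$ is bounded. Fix $\gamma$ as in \eqref{equ-thick}, let
$G=\int_Fe^{itH}\ind_Ee^{-itH}\,dt$, and suppose that \eqref{equ-obs} fails.
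There are unit vectors $g_l$ with $\norm{G^{1/2}g_l}\to0$. By Fact~2 and
Lemma~\ref{lem-u}, $G$ is injective. Hence $g_l\rightharpoonup0$.

\step{Step 1. Localization in energy.}
Take a real $\phi\in C_c^\infty(-1,1)$ with $\int\phi^2=1$. For fixed $j\ge1$
put $\phi_\Lambda=j^{-1/2}\phi((H-\Lambda)/j)$. Then
$\int\norm{\phi_\Lambda g_l}^2\,d\Lambda=1$, and Plancherel's theorem in
$\Lambda$ gives
\[
\int\norm{G^{1/2}\phi_\Lambda g_l}^2\,d\Lambda
=\int|\widehat\phi(s)|^2\norm{G^{1/2}e^{-isH/j}g_l}^2\,ds
\le\norm{G^{1/2}g_l}^2+\eps_j.
\]
Here $\eps_j=\int|\widehat\phi(s)|^2\,|(F+s/j)\setminus F|\,ds$ tends to zero as
$j\to\infty$. Since $g_l\rightharpoonup0$ and $H$ has compact resolvent,
$\int_{-\infty}^{j^8}\norm{\phi_\Lambda g_l}^2\,d\Lambda\to0$ as $l\to\infty$.
So for some $l$ and some $\Lambda=\lambda_j^2\ge j^8$, the vector
$g=\phi_\Lambda g_l$ is nonzero and satisfies
$\norm{G^{1/2}g}^2\le(2\eps_j+1/j)\norm g^2$.

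Let $u_j(t)=e^{-itH}g/\norm g$. Then
$\norm{(H_0-\lambda_j^2)u_j(t)}\le j+\norm V_\infty$. The window
$\cW_j=\cW(\lambda_j,j^2)$ is admissible for large $j$. Denoting the projection
onto its span by $P_j$, we have
\begin{equation}\label{equ-seq}
\int_F\norm{\ind_Eu_j(t)}^2\,dt\to0,\qquad
\sup_t\norm{(1-P_j)u_j(t)}\to0.
\end{equation}

\step{Step 2. The modes of small depth carry no mass.}
Set $v_j=|F|^{-1/2}\ind_F(t)u_j$, so that $\norm{\widehat v_j}_*=1$ and
$\norm{\ind_E\widehat v_j}_*\to0$. For $w\ge1$ let
\[
y_j^w(\tau)=\ind_{[\tau-w,\tau+w]}(H_0)P_j\widehat v_j(\tau).
\]
If $\chi\in C_c^\infty(\R)$, then $(\tau-H_0)\widehat{\chi u_j}$ is the Fourier
transform of $(i\chi'+\chi V)u_j$. Together with \eqref{equ-seq}, this gives
\[
\limsup_j\norm{\widehat v_j-y_j^w}_*\le\mathcal E(w):=
\inf_\chi\Bigl(\norm{|F|^{-1/2}\ind_F-\chi}_{L^2(\R)}
+\frac{\norm{\chi'}_{L^2(\R)}+\norm V_\infty\norm\chi_{L^2(\R)}}w\Bigr),
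\]
and $\mathcal E(w)\to0$ as $w\to\infty$.

The function $y_j^w(\tau)$ vanishes unless $|\tau-\lambda_j^2|\le w+j^2$. For
fixed $w$ and large $j$, the pair $(\sqrt\tau,w)$ is then admissible. Apply
\eqref{equ-gl} to $y_j^w(\tau)$ and take $L^2$ norms in $\tau$. With
$\eps=1/(4\sqrt w)$, we get
\[
\limsup_j\norm{Q_\eps\widehat v_j}_*\le(N(\gamma,\eta)+1)\mathcal E(w)+\eta.
\]
Letting $w\to\infty$ and then $\eta\to0$ yields
\begin{equation}\label{equ-nogl}
\lim_{\eps\to0}\limsup_j\norm{Q_\eps\widehat v_j}_*=0.
\end{equation}

\step{Step 3. Selection of a mode with positive mass.}
By \eqref{equ-thick} and \eqref{equ-lo}, every mode satisfies
$\norm{\ind_Ee_a}^2\ge c_2:=c_*\gamma^3/8$. Fix $\eta>0$ so small that
$c_2(1-\eta)^2-4\eta^2-2\eta\ge c_2/2$. By Step~2 we can fix $0<\eps<1$ and
$w\ge1$ so that $x_j=(1-Q_\eps)y_j^w$ satisfies
$\norm{\widehat v_j-x_j}_*\le\eta$ for large $j$. Then
\[
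1-\eta\le\norm{x_j}_*\le1,\qquad\norm{\ind_Ex_j}_*\le2\eta.
\]
Each $x_j(\tau)$ is a sum of at most $C_\eps$ orthogonal terms. Up to
reflection, each term lies in the span of a $(w,\delta)$-block with
$\delta\ge\eps$. By Lemma~\ref{lem-ui}(i), there is $\beta>0$, independent of
$j$, such that $\mu(S)\le\beta$ implies $\norm{\ind_Sx_j}_*^2\le\eta$. Let
$B=\ind_E$ and choose $N$ with $\mu\{|B_N-B|>\eta\}\le\beta$. Then
\[
\int\ip{B_Nx_j(\tau)}{x_j(\tau)}\,d\tau\le4\eta^2+2\eta.
\]
Write $x_j(\tau)=\sum_ax_{j,a}(\tau)e_a$. Since
$\ip{B_Ne_a}{e_a}=\norm{\ind_Ee_a}^2$, the diagonal terms contribute at least
$c_2(1-\eta)^2$. It follows that
\begin{equation}\label{equ-off}
\sum_{(a,b)}\int|x_{j,a}(\tau)x_{j,b}(\tau)|\,d\tau\ge c_2/2,
\end{equation}
where the sum runs over $a,b\in\cW_j$ with $\delta_a,\delta_b>\eps$,
$0<|n_a-n_b|\le N$ and $|z_a^2-z_b^2|\le2w$.

For such a pair put $\ell=n_b-n_a$. By \eqref{equ-tay},
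$\ell\alpha_a\in\pi\Z+O(1/\lambda_j)$. Thus
$n_a=\lambda_j\cos(\pi p/\ell)+O(1)$ for an integer $|p|\le N$. By
Lemma~\ref{lem-w}(i), the number of pairs is bounded independently of $j$.
Hence \eqref{equ-off} and Plancherel's theorem provide modes $a_j\in\cW_j$ with
\begin{equation}\label{equ-heavy}
\delta_{a_j}>\eps,\qquad\int_F|\ip{u_j(t)}{e_{a_j}}|^2\,dt\ge c>0.
\end{equation}

\step{Step 4. The neighboring modes.}
Abbreviate $n_{a_j},z_{a_j},\alpha_{a_j}$ to $n_j,z_j,\alpha_j$. For
$\ell\in\Z$, let $a(j,\ell)$ be a mode of angular momentum $n_j+\ell$ whose zero
is nearest to $z_j$. If $\cW_j$ contains a mode of this angular momentum, that
mode is $a(j,\ell)$. Write $e_{j,\ell}$ and $f_{j,\ell}$ for the corresponding
functions, and put $\omega_{j,\ell}=z_{a(j,\ell)}^2-z_j^2$. After a diagonal
extraction,
\[
\alpha_j\to\alpha\in(0,\pi),\qquad
\omega_{j,\ell}\to\omega_\ell\in[-\infty,\infty]\quad(\ell\in\Z).
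\]
Let $\cL=\{\ell:|\omega_\ell|<\infty\}$. If $\ell\in\cL$, then
$z_j\dist(\ell\alpha_j,\pi\Z)$ is bounded, by \eqref{equ-tay}. Conversely,
suppose this sequence is bounded. Then the right side of \eqref{equ-tay} crosses
a multiple of $\pi$ as $\omega$ runs through a fixed large interval, so
$\ell\in\cL$.

This description shows that $\cL$ is a subgroup $q\Z$, with $q\ge0$. If
$q\ge1$, write $\alpha_j=\pi p_j/q+\zeta_j/z_j$ with $p_j\in\Z$ and, after
extraction, $\zeta_j\to\zeta\in\R$. Then \eqref{equ-tay} gives
\begin{equation}\label{equ-om}
\omega_\ell=-\frac{\ell^2}{\sin^2\alpha}+\frac{2\zeta\ell}{\sin\alpha}
\qquad(\ell\in\cL).
\end{equation}

Let $m=m_{|\cos\alpha|}$ and $\vartheta(r)=\alpha-\arccos(r^{-1}\cos\alpha)$.
For $\ell\in\cL$, \eqref{equ-Phi} shows that
$\varphi_{a(j,\ell)}-\varphi_{a_j}\to-\ell\vartheta$ uniformly on compact subsets
of $(|\cos\alpha|,1]$. On these sets $-\varphi_{a(j,\ell)}'\asymp z_j$ and
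$\varphi_{a(j,\ell)}''=O(z_j)$, so the cosine of the sum of two such phases
tends weakly to zero. Also $\rho\mapsto\sqrt{m_\rho}$ is continuous in
$L^2(0,1)$, by Scheff\'e's lemma. Lemma~\ref{lem-lo}(iii) therefore gives
\begin{equation}\label{equ-me}
\int_0^1gf_{j,\ell}f_{j,\ell'}\,dr\longrightarrow
\int_0^1g\,m\cos\bigl((\ell-\ell')\vartheta\bigr)\,dr
\qquad(g\in L^\infty(0,1),\ \ell,\ell'\in\cL).
\end{equation}
For $B\in L^\infty(\D)$, define the chord average
\[
B^\sharp(\theta)=\frac12\int_{|\cos\alpha|}^1
\bigl(B(r,\theta+\vartheta(r))+B(r,\theta-\vartheta(r))\bigr)m(r)\,dr.
\]
By \eqref{equ-me}, $\ip{Be_{j,\ell'}}{e_{j,\ell}}$ converges to the Fourier
coefficient of $B^\sharp$ of index $\ell-\ell'$, for $\ell,\ell'\in\cL$.

\step{Step 5. The limiting equation and unique continuation.}
The functions $c_{j,\ell}(t)=e^{itz_j^2}\ip{u_j(t)}{e_{j,\ell}}$ satisfy
$\sum_\ell|c_{j,\ell}|^2\le1$ and
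\begin{equation}\label{equ-ode}
ic_{j,\ell}'=\omega_{j,\ell}c_{j,\ell}+e^{itz_j^2}\ip{Vu_j}{e_{j,\ell}}.
\end{equation}
For $\ell\notin\cL$, division by $\omega_{j,\ell}$ shows that $c_{j,\ell}\to0$
weak-star in $L^\infty(\R)$. For $\ell\in\cL$, the functions $c_{j,\ell}$ are
Lipschitz uniformly in $j$. After extraction, they converge locally uniformly
to some $c_\ell$. Put
\[
U(t,\theta)=\sum_{\ell\in\cL}c_\ell(t)e^{i\ell\theta}.
\]
This function is bounded in $L^2(\T)$, and $\int_F|c_0|^2\,dt>0$ by
\eqref{equ-heavy}.

We claim that for $B\in L^\infty(\D)$ and $\ell\in\cL$,
\begin{equation}\label{equ-lim}
e^{itz_j^2}\ip{Bu_j(t)}{e_{j,\ell}}\longrightarrow
\frac1{2\pi}\int_\T B^\sharp(\theta)U(t,\theta)e^{-i\ell\theta}\,d\theta
\quad\text{weak-star in }L^\infty(\R).
\end{equation}
With $B_N$ in place of $B$, \eqref{equ-seq} shows that the left side is
$\sum_{|\ell'-\ell|\le N}c_{j,\ell'}\ip{B_Ne_{j,\ell'}}{e_{j,\ell}}+o(1)$, and
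Step~4 gives the limit. To pass to $B$, note that \eqref{equ-me} and Jensen's
inequality give
\[
\lim_j\norm{(B-B_N)e_{j,\ell}}^2=\int|B-B_N|^2m\,d\mu
\ge\frac1{2\pi}\int_\T|(B-B_N)^\sharp|^2\,d\theta.
\]
The middle integral tends to zero as $N\to\infty$. This proves \eqref{equ-lim}.

Take $B=\ind_E$. By \eqref{equ-seq} and \eqref{equ-lim}, for almost every
$t\in F$ the function $\ind_E^\sharp U(t)$ is orthogonal to all
$e^{i\ell\theta}$, $\ell\in\cL$. It is therefore orthogonal to $U(t)$, that is,
$\int_\T\ind_E^\sharp|U(t)|^2\,d\theta=0$. The function $\ind_E^\sharp$ is
nonnegative, and its mean $\int_Em\,d\mu$ is positive by \eqref{equ-thick}.
Hence
\begin{equation}\label{equ-van}
U=0\quad\text{a.e. on }F\times S,\qquad S=\{\ind_E^\sharp>0\},\quad|S|>0.
\end{equation}

If $q=0$, then $U=c_0$, and \eqref{equ-van} contradicts $\int_F|c_0|^2>0$.
Let $q\ge1$, and let $W$ be the average of $V^\sharp$ over the rotations by
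multiples of $2\pi/q$. By \eqref{equ-om}, \eqref{equ-ode} and \eqref{equ-lim},
$U$ is a weak solution of
\[
i\partial_tU=\mathcal AU,\qquad
\mathcal A=\frac1{\sin^2\alpha}\partial_\theta^2
-\frac{2i\zeta}{\sin\alpha}\partial_\theta+W(\theta),
\]
on the circle of length $2\pi/q$. Since $W$ is real and bounded, $\mathcal A$ is
self-adjoint and bounded above, with compact resolvent. Duhamel's formula and
Gronwall's inequality give $U(t)=e^{-it\mathcal A}U(0)$. The eigenfunctions of
$\mathcal A$ have isolated zeros, by uniqueness for the ordinary differential
equation. Lemma~\ref{lem-u} and \eqref{equ-van} now give $U=0$, which again
contradicts $\int_F|c_0|^2>0$.
\end{proof}

\section{Necessary conditions and completion of the proof}
\subsection{Whispering gallery modes and the density condition}
We test observability with the modes $(n,1)$. When $V\ne0$ these are not
stationary, and we must check that the potential does not move their mass to
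much greater depths.

\begin{proposition}\label{prop-nec}
If $d(E)=0$, there are normalized solutions $u_j$ of \eqref{equ-sch} such that
$\sup_{|t|\le T}\norm{\ind_Eu_j(t)}\to0$ for every $T>0$.
\end{proposition}
\begin{proof}
Choose $s_j\to0$ with $\mu(E\cap A_{s_j})=o(s_j)$. By Lemma~\ref{lem-pr}, the
mode $(n,1)$ has $\kappa_a\asymp1$, so its depth is comparable to $n^{-2/3}$.
We can therefore choose $a_j=(n_j,1)$ whose depths $\delta_j$ satisfy
\begin{equation}\label{equ-ch}
\delta_j/s_j\to0,\qquad\mu(E\cap A_{s_j})/\delta_j\to0.
\end{equation}
Put $z_j=z_{a_j}$ and $u_j(t)=e^{-itH}e_{a_j}$. Since $\norm{(H-z_j^2)u_j(t)}$
is conserved, we have $\norm{(H_0-z_j^2)u_j(t)}\le2\norm V_\infty$. If $P_j$
projects onto the span of $\cW(z_j,z_j/C_0)$, it follows that
$\sup_t\norm{(1-P_j)u_j(t)}\to0$.

\step{Step 1. Control of the transfer between depths.}
Fix an integer $N\ge2$. For $0\le l\le N$, let $\eps_l=N^{2l}\delta_j$ and
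$Q^l=Q_{\eps_l}$. Take $j$ so large that $\eps_N\le1$. Let $l<N$ and
$s=N\eps_l$. Distinct modes of a window remain orthogonal after restriction to
a radial set. Hence Lemma~\ref{lem-lo}(i) and (ii) give
\[
\norm{\ind_{\D\setminus A_s}Q^lP_j}^2\le4/N,\qquad
\norm{\ind_{A_s}(1-Q^{l+1})P_j}^2\le C/N
\]
in operator norm. Splitting $\D$ into $A_s$ and its complement, we obtain
\[
|\ip{V(1-Q^{l+1})u_j}{Q^lu_j}|\le C\norm V_\infty\bigl(N^{-1/2}+o(1)\bigr),
\]
where $o(1)$ refers to $j\to\infty$ and is uniform in $t$. Since $Q^l$ commutes
with $H_0$,
\begin{align*}
\frac d{dt}\norm{Q^lu_j}^2&=2\Imm\ip{V(1-Q^l)u_j}{Q^lu_j}\\
&\ge-C\norm V_\infty\bigl(\norm{(Q^{l+1}-Q^l)u_j}+N^{-1/2}+o(1)\bigr),
\end{align*}
and the opposite derivative obeys the same bound. The projections
$Q^{l+1}-Q^l$ are mutually orthogonal, so the mean of
$\norm{(Q^{l+1}-Q^l)u_j}$ over $0\le l<N$ is at most $N^{-1/2}$. We average in
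$l$ and integrate in time. Since $\norm{Q^lu_j(0)}=1$ and $Q^l\le Q^N$, this
gives
\begin{equation}\label{equ-stay}
\sup_{|t|\le T}\norm{(1-Q^N)u_j(t)}^2\le CT\norm V_\infty\bigl(N^{-1/2}+o(1)\bigr).
\end{equation}

\step{Step 2. The observed mass.}
A mode in the range of $Q^NP_j$ has $\delta_a\le N^{2N}\delta_j$, and hence
$\kappa_a\le C_N$. By Lemma~\ref{lem-w}(ii), there are at most $C_N$ such
modes. Each of them has $\kappa_a/\delta_a=z_a\delta_a^{1/2}\le C_N/\delta_j$.
By Lemma~\ref{lem-lo}(i) and \eqref{equ-ch},
\[
\norm{\ind_Ee_a}^2\le C_N\Bigl(\frac{\mu(E\cap A_{s_j})}{\delta_j}
+\frac{\delta_j}{s_j}\Bigr)\longrightarrow0.
\]
Thus $\norm{\ind_EQ^NP_j}\to0$ in operator norm. By \eqref{equ-stay},
\[
\limsup_j\sup_{|t|\le T}\norm{\ind_Eu_j(t)}^2\le CT\norm V_\infty N^{-1/2}.
\]
The sequence $u_j$ does not depend on $N$, so we may let $N\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}
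\begin{proof}
Proposition~\ref{prop-suf} shows that (i) implies (iv). Clearly (iv) implies
(iii), and (iii) implies (ii). If (i) fails, the solutions of
Proposition~\ref{prop-nec} violate \eqref{equ-obs} on every interval $(0,T)$.
Hence (ii) implies (i).
\end{proof}

\end{document}
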